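# Near-Optimal Scheduling in Heavy Traffic Without Complete Resource Pooling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heavy-traffic optimal scheduling is well understood when a network has one bottleneck. With many bottlenecks the problem is high-dimensional, and performance guarantees have been limited to special networks. We show that the optimal heavy-traffic holding cost of every generalized switch equals, up to logarithmic factors, the value of an explicit convex program. The solution of the program gives a scheduling policy within a factor $O(\log^2\Lambda)$ of optimal, where $\Lambda$ bounds the size of the network's description and the magnitude of its data. The factor does not depend on the load, and it holds even against schedulers that know the future. In contrast, MaxWeight can lose a factor of order $n/\log n$ with $n$ queues. As an application, the optimal cost of a uniformly loaded input-queued switch with arbitrary holding costs is given, up to logarithms, by the minimum spanning tree of the cost matrix.

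**Keywords:** Heavy-traffic analysis, generalized switch, Complete Resource Pooling, approximation algorithms

## 1. Introduction

Heavy-traffic analysis is used to evaluate a given control algorithm and to find out how well any algorithm can do. Under the Complete Resource Pooling (CRP) condition, both tasks reduce to the study of a single server queue. Hurtado-Lange and Maguluri (2020) make this reduction transparent with moment generating functions (MGFs). They show that a generalized switch under MaxWeight collapses to one exponentially distributed workload, and they name systems without CRP as the long-term goal.

Without CRP, the evaluation of MaxWeight has advanced considerably (Maguluri and Srikant 2016, Hurtado-Lange and Maguluri 2022, Jhunjhunwala and Maguluri 2022). Much less is known about the best achievable cost. The standard approach leads to a Brownian control problem whose dimension grows with the number of bottlenecks. That problem is rarely solvable, and the cost of discretizing it is exponential in its dimension. To our knowledge, no efficiently computable policy was known to be within a polylogarithmic factor of optimal in every generalized switch.

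In this paper we give such a policy. We let the service rates respond linearly to past fluctuations in arrivals and channel states. We then replace each requirement that a random quantity be nonnegative by the requirement that its standard deviation not exceed its mean. The result is a second-order cone program of polynomial size, and its size does not grow with the load. Theorem 1 shows that this replacement costs only logarithmic factors, in both directions.

The main step is the lower bound, which must cover nonlinear policies. Queue lengths and unused capacities are nonnegative. An MGF bound shows that the linear part of a nonnegative variable is not much larger than its mean, once rare events are removed. The queue dynamics are linear, so the linear parts of an arbitrary policy satisfy them too, and they form a feasible point of the program. For the upper bound we add safety margins to the optimal linear response and round it to schedules.

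The result is an approximation and does not identify the exact optimal constant. It concerns heavy traffic, namely a gap to capacity below a fixed inverse power of $\Lambda$. We have not optimized constants or exponents.

### 1.1. Notation

Inequalities between vectors are componentwise, $\mathbf 1$ is a vector of ones, and $y_+=\max\{y,0\}$. The $i$th row of a matrix $A$ is $A_i$. For a sequence of matrices $K(0),\dots,K(N)$ we write
$$\|K_i\|=\Big(\sum_l\|K_i(l)\|^2\Big)^{1/2},$$
with Euclidean norms on the right. The letter $C$ denotes an absolute constant that may change from line to line.

## 2. Related Work

The generalized switch is due to Stolyar (2004), who proved that MaxWeight minimizes the workload under CRP. Eryilmaz and Srikant (2012) gave steady-state proofs, and Meyn (2009) designed MaxWeight variants for linear costs. Xie et al. (2026) study heavy-traffic optimality in a model with job sizes.

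Without CRP, Maguluri and Srikant (2016) showed that MaxWeight is within a factor of two of optimal in the input-queued switch with equal costs. Shah, Walton and Zhong (2014) obtained a general bound proportional to the number of resource constraints, and noted that their policy need not be optimal in general networks. The joint scaling of the input-queued switch in size and load is a separate question, which we do not address (see Ameen and Wang 2026). For unequal holding costs, Lu et al. (2017) study optimal scheduling of the $2\times2$ switch, and Lu et al. (2019) analyze a weighted MaxWeight.

Brownian control problems were introduced by Harrison (1988). Ata, Harrison and Si (2023) solve high-dimensional instances numerically. Bertsimas, Paschalidis and Tsitsiklis (1994) give tractable lower bounds for multiclass networks, without a general bound on the gap.

Several of our tools come from elsewhere. Linear decision rules with safety margins go back to Charnes and Cooper (1963), and reviewing the control in blocks follows Harrison (1998). Lemma 1(c) is a form of the level-one inequality of Talagrand (1996). Linear constructions are also known to be optimal up to logarithms in differential privacy (Nikolov, Talwar and Zhang 2013).

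## 3. The linearization method

### 3.1. A general queueing model

There are $n$ queues, and time is slotted. In slot $t$ the arrival vector is $a(t)\ge0$ and the channel state is $\tau(t)$, which lies in a finite set $\mathcal T$. The pairs $(a(t),\tau(t))$ are i.i.d. over time, with any dependence within a slot. We call them the environment. Let $\lambda=\mathbb E\,a(t)$ and $\psi_\tau=\mathbb P(\tau(t)=\tau)>0$.

The controller chooses a schedule $s(t)$ from a finite set $\mathcal S_{\tau(t)}\subset\mathbb R^n$, and
$$q(t+1)=\big(q(t)+a(t)-s(t)\big)_+,\qquad q(0)=0 .$$
Negative entries of a schedule are allowed. They model routing to another queue, where a dummy job is sent if the upstream queue is empty.

Given holding costs $c_i\ge1$, the cost of a policy is
$$\limsup_{t\to\infty}\frac1t\sum_{v<t}\mathbb E\langle c,q(v)\rangle .$$
Let $\mathrm{OPT}$ be the infimum of the cost over all policies, including randomized policies and policies that know the entire future.

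The realized service in slot $t$ is $q(t)+a(t)-q(t+1)$. For each $\tau$ we are given a polytope
$$P_\tau=B_\tau X_\tau,\qquad X_\tau=\{x:G_\tau x\le h_\tau\}\ \text{bounded},$$
with two properties:

- $P_\tau$ contains $\mathcal S_\tau$ and every service vector that can be realized in state $\tau$.
- Every point of $P_\tau$ is dominated by a convex combination of schedules in $\mathcal S_\tau$.

For the usual generalized switch, $P_\tau$ is the set of nonnegative vectors dominated by such a combination. It can be described by its facets, or by time-sharing weights with $|\mathcal S_\tau|+2n+1$ inequalities.

We stack the channel states. Write $x=(x_\tau)_\tau$, let $X=\prod_\tau X_\tau=\{x:Gx\le h\}$, and let $m$ be the number of rows of $G$. Put $Bx=\sum_\tau\psi_\tau B_\tau x_\tau$. The heavy-traffic parameter $\epsilon$ is the largest number for which some $x^\circ\in X$ satisfies
$$Bx^\circ\ge\lambda+\epsilon\mathbf 1 .$$
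We assume $\epsilon>0$. We make no assumption on the number of bottlenecks.

Let $\omega(t)$ be a standardized version of the environment. That is, $\omega(t)$ is a function of $(a(t),\tau(t))$ with mean zero and identity covariance, and $a(t)-\lambda$ and the variables $1_{\{\tau(t)=\tau\}}-\psi_\tau$ are linear in $\omega(t)$. Define the matrix $M(x)$, which is affine in $x$, by
$$a(t)-\lambda-\sum_\tau\big(1_{\{\tau(t)=\tau\}}-\psi_\tau\big)B_\tau x_\tau=M(x)\,\omega(t).$$
If $Bx=\lambda$, the left side is $a(t)-B_{\tau(t)}x_{\tau(t)}$.

**Definition 1 (Size).** A *size* of the network is an integer $\Lambda\ge\Lambda_0$ that bounds $n$, $m$, $|\mathcal T|$, all $1/\psi_\tau$, all $c_i$, all $a_i(t)$, the norm $\|\omega(t)\|$, and the absolute entries of the points of every $P_\tau$. Here $\Lambda_0$ is a large absolute constant. We write $L=\log\Lambda$.

### 3.2. The method in the single server queue

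Consider one queue with constant service, slack $\epsilon$ and arrival variance $v^2$. Suppose that a unit of standardized noise leaves an amount $K(l)$ in the queue after $l$ slots, with $K(0)=v$. The service then responds by $R(l)=K(l-1)-K(l)$.

In this linear model the queue has standard deviation $\|K\|$, and the unused service has standard deviation $\|R\|$. The unused service is nonnegative with mean $\epsilon$, so we require $\|R\|\le\epsilon$. If $K(l)\to0$, then
$$v^2=\sum_l\big(K(l-1)^2-K(l)^2\big)\le2\|K\|\,\|R\| .$$
Hence $\|K\|\ge v^2/(2\epsilon)$, and a geometric sequence attains this as $\epsilon\downarrow0$. This is the mean of the classical exponential limit.

### 3.3. General framework

Set
$$\delta=\Lambda^{-14}/\epsilon,\qquad N=\Lambda^{50}.$$

**Definition 2 (The program).** Let $\mathcal V$ be the optimal value of the following problem in the vector $\bar x$ and the matrices $R(1),\dots,R(N)$:
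$$
\begin{aligned}
\text{minimize}\quad&\delta\sum_{i=1}^n c_i\|K_i\|\\
\text{subject to}\quad&B\bar x=\lambda,\\
&K(l)=M(\bar x)-B\big(R(1)+\dots+R(l)\big),&&0\le l\le N,\\
&\|G_jR\|\le\delta\,(h_j-G_j\bar x),&&1\le j\le m .
\end{aligned}\tag{1}
$$

Think of time in blocks of $\delta^2$ slots. Then $\delta\|K_i\|$ is the standard deviation of queue $i$, and $\|G_jR\|/\delta$ is that of the slack in inequality $j$. Problem (1) is a second-order cone program whose size is polynomial in $\Lambda$.

For a block length $b$, block $k$ consists of the slots $(k-1)b,\dots,kb-1$. Its noise is
$$W_k=b^{-1/2}\sum_{t\in\text{block }k}\omega(t).$$
We use three lemmas, which are proved in Appendix A.

**Lemma 1.** Let $b\ge\Lambda^2$, let $W$ stack finitely many of the $W_k$, and let $Y=\langle e,W\rangle$ for a unit vector $e$.

(a) $\mathbb E Y^4\le4$.

(b) $\mathbb E e^{sY}\le e^{s^2}$ for $|s|\le\sqrt b/\Lambda$. Hence $\mathbb P(|Y|>z)\le2e^{-z^2/4}$ for $0\le z\le2\sqrt b/\Lambda$.

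(c) Let $1\le\log D\le b/\Lambda^2$. If a random variable $f$ satisfies $0\le f\le D\mu$ and $\mathbb Ef\le\mu$, then $\|\mathbb E[fW]\|\le3\mu\sqrt{\log D}$.

**Lemma 2.** Let $\kappa>0$.

(a) (Kingman 1962.) If $Y_1,Y_2,\dots$ are i.i.d. with mean at most $-\kappa$ and variance at most $v^2$, then $\mathbb E\sup_{j\ge0}(Y_1+\dots+Y_j)\le v^2/(2\kappa)$.

(b) If $A_0,A_1,\dots$ are identically distributed, then for every $z$,
$$\mathbb E\sup_{j\ge0}(A_j-\kappa j)\le z+\mathbb E(A_0-z)_++\frac{\mathbb E(A_0-z)_+^2}{2\kappa}.$$

**Lemma 3.** For every $y\in P_\tau$ there is a sequence of schedules in $\mathcal S_\tau$ in which any $p$ consecutive terms sum to at least $py-8\Lambda^2\mathbf 1$.

**Definition 3 (The policy).** Let $(\bar x,R)$ solve (1), and put
$$\sigma=h-G\bar x,\qquad \theta=\Lambda^{-6},\qquad x^\theta=(1-\theta)\bar x+\theta x^\circ,$$
$$\gamma=120\sqrt L,\qquad b=\lceil\gamma^2\delta^2\rceil,\qquad \nu_\tau=\lceil\psi_\tau b/2\rceil .$$
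Let $\ell\in\{1,\dots,N\}$ minimize $\sum_ic_i\|K_i(\ell)\|$. The controller simulates $N$ independent blocks of the environment before time $0$. In block $k$ it proceeds as follows.

1. Compute $u_k=b^{-1/2}\sum_{l=1}^{\ell}R(l)W_{k-l}$. If $|G_ju_k|\le\sigma_j/4$ for all $j$, set $\bar u_k=u_k$. Otherwise *reject* $u_k$ and set $\bar u_k=0$.
2. In the first $\nu_\tau$ slots of the block that have channel state $\tau$, the target service is $B_\tau\big(x^\theta_\tau+(\psi_\tau b/\nu_\tau)\,\bar u_{k,\tau}\big)$. In the later slots with state $\tau$, it is $B_\tau x^\theta_\tau$.
3. Follow each target with the schedules of Lemma 3.

The targets lie in $P_\tau$, because $h-Gx^\theta\ge\sigma/2$ and $\psi_\tau b/\nu_\tau\le2$. The policy uses only past observations and the current channel state.

## 4. Generalized switch

### 4.1. The method applied to generalized switches

**Theorem 1.** Consider a network of size $\Lambda$ with $\epsilon\le\Lambda^{-40}$. Then (1) is feasible, and the following hold.

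(a) $\displaystyle\mathcal V\le CL\cdot\mathrm{OPT}+\frac4{\Lambda^{11}\epsilon}$.

(b) Under the policy of Definition 3, $\displaystyle\mathbb E\langle c,q(t)\rangle\le CL\,\mathcal V+\frac C{\Lambda^2\epsilon}$ for all $t$.

In particular, the cost of this policy is at most
$$C(\log\Lambda)^2\,\mathrm{OPT}+\frac1{\Lambda\epsilon}.$$

The additive term can be dropped when a bottleneck has nondegenerate noise. By the definition of $\epsilon$, there is $y\ge0$ with $\sum_iy_i=1$ such that
$$Z(t)=\langle y,a(t)\rangle-\max_{s\in P_{\tau(t)}}\langle y,s\rangle$$
has mean $-\epsilon$.

**Corollary 1.** If in addition $\operatorname{Var}Z(t)\ge4/\Lambda$, then the cost of the policy is at most $C(\log\Lambda)^2\,\mathrm{OPT}$.

*Proof.* Under any policy, $\langle c,q\rangle\ge\langle y,q\rangle$ dominates the single server queue with increments $Z(t)$. The unused service of that queue has stationary mean $\epsilon$ and is at most $2\Lambda$. Setting the drift of the squared queue length to zero gives
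$$\mathrm{OPT}\ge\frac{\operatorname{Var}Z}{2\epsilon}-\Lambda\ge\frac1{\Lambda\epsilon}.\qquad\square$$

The next proposition shows that MaxWeight has no such guarantee, and that the logarithm in Theorem 1(b) is necessary. It is proved in Appendix B.

**Proposition 1.** The following statements hold for all sufficiently small $\epsilon$.

(a) For each $n\ge2$ there is a generalized switch with $n$ queues and unit costs in which MaxWeight costs at least $n/(3\epsilon)$, while the policy of Definition 3 costs at most $C(\log n)/\epsilon$.

(b) For each large $\Lambda$ there is a two-queue network of size $\Lambda$ with $\mathrm{OPT}\ge\mathcal V\log\Lambda/C$.

### 4.2. The method applied to the input-queued switch

Consider a $d\times d$ input-queued switch with $d\ge2$. Arrivals are independent Bernoulli variables with mean $\rho/d$, and the holding costs $c_e\ge1$ are arbitrary. Regard the queues $e$ as the edges of the complete bipartite graph on the $2d$ ports. Let $\mathrm{MST}$ be the minimum total cost of a spanning tree of this graph.

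Here $P$ is the set of doubly substochastic matrices and $B=I$. Therefore $\bar x=\lambda$, every port constraint has slack $1-\rho$, and $\epsilon=(1-\rho)/d$. We can take $\Lambda=\Lambda_0d^2\lceil\max_ec_e\rceil$.

**Proposition 2.** If $1-\rho\le\Lambda^{-40}$, then
$$\frac1{C\log\Lambda}\cdot\frac{\mathrm{MST}}{1-\rho}\ \le\ \mathrm{OPT}\ \le\ C(\log\Lambda)^3\,\frac{\mathrm{MST}}{1-\rho}.$$

*Proof.* Since $\mathrm{MST}\ge2d-1$, the additive terms in Theorem 1 are negligible. It suffices to prove
$$\frac{\mathrm{MST}}{64(1-\rho)}\le\mathcal V\le C\log^2(2d)\,\frac{\mathrm{MST}}{1-\rho}.$$

Let $A$ be the signed incidence matrix, with sign $+$ at inputs and $-$ at outputs. Put $z=A(a(t)-\lambda)$. For a set $S$ of ports, $z(S)=\sum_{v\in S}z_v$ is a signed sum over the edges that leave $S$. There are at most $d|S|$ such edges, and at least $d|S|/2$ if $|S|\le d$. Each has variance between $1/(4d)$ and $1/d$. Hence
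$$\operatorname{Var}z(S)\le|S|,\qquad\text{and}\qquad\operatorname{Var}z(S)\ge|S|/8\ \text{ if }|S|\le d .$$

*Lower bound.* Take a feasible point and a nonempty $S$ with $|S|\le d$, and let $k(l)=\sum_{v\in S}A_vK(l)$. Then $\|k(0)\|^2\ge|S|/8$. By the port constraints, the increments of $k$ have total norm at most $|S|\delta(1-\rho)$.

If $\|k(l)\|^2\le\|k(0)\|^2/2$ for some $l$, then telescoping as in Section 3.2 gives
$$|S|/16\le2\|k\|\,|S|\,\delta(1-\rho).$$
Otherwise $\|k\|\ge\sqrt N/4$. In both cases,
$$\sum_{e\text{ leaving }S}\delta\|K_e\|\ \ge\ \delta\|k\|\ \ge\ \frac1{32(1-\rho)} .$$

Let $g(r)$ be the number of components of the graph formed by the edges with $c_e\le r$. At most one component has more than $d$ ports, and each edge leaves at most two components. Therefore
$$\sum_{e:\,c_e>r}\delta\|K_e\|\ge\frac{g(r)-1}{64(1-\rho)} .$$
Integrate over $r>0$ and use $\int_0^\infty(g(r)-1)\,dr=\mathrm{MST}$.

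*Upper bound.* Root a minimum spanning tree and list the ports in depth-first order, so that every subtree is an interval. For a vector $y$ with zero sum, let $\Phi y$ be the unique vector supported on the tree with $A\Phi y=y$. Its entry on a tree edge is $\pm y(S)$, where $S$ is the subtree below that edge.

Halve the list recursively $H=\lceil\log_22d\rceil$ times. At level $p$, the nonempty parts have sizes within a factor two of $k_p=2d/2^p$. Let $E_p$ be the operator that averages over these parts, and put $\Pi_p=E_p-E_{p-1}$. Then $\sum_{p=1}^H\Pi_pA=A$.

Each entry of $\Pi_pz$ has standard deviation at most $C/\sqrt{k_p}$. The vector $\Pi_pz$ sums to zero on every part of level $p-1$, and an interval cuts at most two such parts. So the sum of $\Pi_pz$ over any interval has standard deviation at most $C\sqrt{k_p}$.

Let $K(0)=M$, and for $l\ge1$ put
$$K(l)=\Phi\sum_{p=1}^H\Big(1-\frac l{N_p}\Big)_+\Pi_pAM,\qquad N_p=\Big\lceil\frac{C_1H^2}{k_p\,\delta^2(1-\rho)^2}\Big\rceil\le N .$$
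Set $R(l)=K(l-1)-K(l)$. Then $AR(l)=\sum_p1_{\{l\le N_p\}}\Pi_pAM/N_p$. For a large absolute constant $C_1$, every port $v$ satisfies
$$\|A_vR\|\le\sum_p\frac C{\sqrt{k_pN_p}}\le\delta(1-\rho).$$
Edges outside the tree have $\|K_e\|\le1$. Tree edges have
$$\|K_e\|\le1+\sum_pC\sqrt{k_pN_p}\le1+\frac{CH^2}{\delta(1-\rho)} .$$
The constraints that come from $x_e\ge0$ hold because $\|R_e\|\le2\|K_e\|\le\Lambda^{15}\le\delta\rho/d$. The objective is at most $\delta\Lambda^2+CH^2\,\mathrm{MST}/(1-\rho)$, and the first term is negligible. $\square$

### 4.3. Proof of Theorem 1(a)

We first record a crude bound. In state $\tau$, use an independent random schedule whose mean dominates $B_\tau x^\circ_\tau$. Lemma 2(a) gives $\mathbb Eq_i(t)\le2\Lambda^2/\epsilon$. Since $\sum_ic_i\le\Lambda^2$,
$$\mathrm{OPT}\le2\Lambda^4/\epsilon .\tag2$$
Now fix any policy with finite cost $J$. We construct a feasible point of (1) with objective at most $CLJ+4\Lambda^{-11}/\epsilon$.

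**Step 1. Pass to a stationary process.**

Choose $x(t)\in X_{\tau(t)}$ so that $B_{\tau(t)}x(t)$ is the realized service. Shift the process $(a,\tau,x,q)$ by a uniform random time in $\{0,\dots,t-1\}$, and let $t\to\infty$. The queue lengths are tight because $J<\infty$, and the other components lie in compact sets.

A subsequential weak limit is therefore stationary. Its environment is i.i.d. with the original law, and it satisfies
$$q(t+1)=q(t)+a(t)-B_{\tau(t)}x(t),\qquad\langle c,\mu\rangle\le J,\quad\text{where }\mu=\mathbb E\,q(t).$$
We work with this limit. Put $\bar x_\tau=\mathbb E[x(t)\mid\tau(t)=\tau]$. Stationarity gives $B\bar x=\lambda$. Write $M=M(\bar x)$ and $\sigma=h-G\bar x\ge0$, and note that $\|M_i\|\le2\Lambda$.

In this proof we use $D=N^5$ and the block length
$$b=\Big\lfloor\frac{\delta^2}{441\log D}\Big\rfloor .$$
Since $\delta\ge\Lambda^{26}$, we have $b\ge\Lambda^2\log D$. Define
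$$Q_k=q(kb),\qquad U_{k,\tau}=\frac1{\psi_\tau b}\sum_{t\in\text{block }k}1_{\{\tau(t)=\tau\}}\big(x(t)-\bar x_\tau\big).$$
Summing the dynamics over a block gives
$$Q_k-Q_{k-1}=\sqrt b\,MW_k-b\,BU_k .\tag3$$

If row $j$ of $G$ belongs to channel state $\tau$, then $G_jU_k=f^+_{j,k}-f^-_{j,k}$, where
$$f^+_{j,k}=\frac1{\psi_\tau b}\sum_{t\in\text{block }k}1_{\{\tau(t)=\tau\}}\,\sigma_j,\qquad f^-_{j,k}=\frac1{\psi_\tau b}\sum_{t\in\text{block }k}1_{\{\tau(t)=\tau\}}\big(h_j-G_jx(t)\big).$$
Both variables are nonnegative with mean $\sigma_j$.

**Step 2. Remove rare events and take linear parts.**

Let $\mathcal E$ be the event that $Q_{k,i}\le D\mu_i$ and $f^\pm_{j,k}\le D\sigma_j$ for all $i$, $j$ and all blocks $k\le3N$, including $Q_0$. By Markov's inequality,
$$\beta:=\mathbb P(\mathcal E^c)\le\frac{(3N+1)(n+2m)}D\le\frac1{36N^3}.$$
For a sequence $Y_k$ of random vectors or scalars, define
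$$\widehat Y(l)=\frac1N\sum_{k=N+1}^{2N}\mathbb E\big[1_{\mathcal E}\,Y_{k+l}W_k^{\top}\big].$$
We use $-N-1\le l\le N$ for $Q$, and $|l|\le N$ for the other sequences.

Let $W$ stack $W_{N+1},\dots,W_{2N}$. By Jensen's inequality and Lemma 1(c),
$$\sum_l\|\widehat Q_i(l)\|^2\le\frac1N\sum_{k=0}^{3N}\big\|\mathbb E[1_{\mathcal E}Q_{k,i}W]\big\|^2\le36\,\mu_i^2\log D .$$
The same argument applies to $f^+_j$ and $f^-_j$. Hence
$$\|\widehat Q_i\|\le6\mu_i\sqrt{\log D},\qquad\|G_j\widehat U\|\le12\,\sigma_j\sqrt{\log D}.\tag4$$

Without the factor $1_{\mathcal E}$, the matrix $\widehat W(l)$ would equal $1_{\{l=0\}}I$. By the Cauchy–Schwarz inequality and Lemma 1(a), the difference has operator norm at most $2\sqrt\beta$. From (3),
$$\widehat Q(l)-\widehat Q(l-1)=\sqrt b\,M\widehat W(l)-b\,B\widehat U(l),\qquad|l|\le N.\tag5$$

**Step 3. Fold negative lags onto positive lags.**

The policy may anticipate, so negative lags can contribute. Define
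$$R(1)=\sqrt b\,\big(\widehat U(-1)+\widehat U(0)+\widehat U(1)\big),\qquad R(l)=\sqrt b\,\big(\widehat U(-l)+\widehat U(l)\big)\quad(2\le l\le N).$$
By (4),
$$\|G_jR\|\le12\sqrt{3b\log D}\;\sigma_j\le\delta\sigma_j .$$
So $(\bar x,R)$ is feasible for (1).

Sum (5) over the lags from $-l$ to $l$. For $1\le l\le N$ this gives
$$K(l)=\frac{\widehat Q(l)-\widehat Q(-l-1)}{\sqrt b}-M\Delta(l),$$
where $\Delta(l)$ has operator norm at most $6N\sqrt\beta\le N^{-1/2}$. Using $K(0)=M$ and (4),
$$\|K_i\|\le2\|M_i\|+9\mu_i\sqrt{(\log D)/b}.$$
Since $\delta\le30\sqrt{b\log D}$ and $\log D=250L$, the objective is at most
$$4\Lambda^3\delta+270\,(\log D)\,\langle c,\mu\rangle\le4\Lambda^{-11}/\epsilon+CLJ .$$

The feasible set of (1) is compact because $X$ is bounded, so the minimum is attained. Taking the infimum over policies proves (a). $\square$

### 4.4. Proof of Theorem 1(b)

We use the notation of Definition 3, with $M=M(\bar x)$. By part (a) and (2), $\mathcal V\le\Lambda^5/\epsilon$. Put
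$$\eta=\theta\epsilon,\qquad\kappa=\eta b/8,\qquad V_i=\sqrt b\,\big(\|K_i\|+\sqrt N\|K_i(\ell)\|\big).$$
By the choice of $\ell$ and the Cauchy–Schwarz inequality,
$$\sqrt N\sum_ic_i\|K_i(\ell)\|\le\sum_ic_i\|K_i\|=\mathcal V/\delta .$$
We therefore have
$$\sum_ic_iV_i\le4\gamma\mathcal V\le\frac{\Lambda^6}\epsilon,\qquad\sum_ic_i\|K_i(\ell)\|^2\le\frac{\Lambda^{38}}N,\tag6$$
$$\Lambda^{52}\le b\le\frac{\Lambda^{-27}}{\epsilon^2},\qquad\kappa\ge\frac{\Lambda^{-34}}\epsilon\ge16\Lambda^3 .\tag7$$
Fix a queue $i$. Its length is
$$q_i(t)=\max_{0\le t_0\le t}\ \sum_{v=t_0}^{t-1}\big(a_i(v)-s_i(v)\big).$$

**Step 1. Decompose the net input.**

In slot $v$, the arrivals minus the target service of queue $i$ equal
$$M_i\omega(v)+Y(v)-g(v).$$
Here $Y(v)$ is the $i$th entry of $-\theta B_{\tau(v)}(x^\circ_{\tau(v)}-\bar x_{\tau(v)})$, and $g(v)$ is the part of the target that comes from $\bar u_k$. The $Y(v)$ are i.i.d., with mean at most $-\eta$ and $|Y(v)|\le2\theta\Lambda$. Also $|g(v)|\le2\Lambda$.

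A block has at most $2\Lambda$ targets. By Lemma 3, over any interval inside a block the scheduled service falls short of the targets by at most $16\Lambda^3$.

*Complete blocks.* Define
$$X_k=\sqrt b\sum_{l=0}^{\ell-1}\big(K_i(l)-K_i(\ell)\big)W_{k-l},\qquad Z_k=\sqrt b\,K_i(\ell)W_k,\qquad Y'_k=b\,(Bu_k)_i .$$
The recursion for $K$ in (1) gives
$$\sqrt b\,M_iW_k-Y'_k=X_k-X_{k-1}+Z_k .$$
The variables $X_k$ and $Y'_k$ are linear in the noise, with standard deviations at most $V_i$ and $2V_i$.

Call a block *short* if some state $\tau$ occurs in it fewer than $\nu_\tau$ times. If $u_k$ is not rejected and the block is not short, then $g$ sums to $Y'_k$ over the block. So in all cases,
$$\sum_{v\in\text{block }k}\big(M_i\omega(v)-g(v)\big)\le X_k-X_{k-1}+Z_k+e_k,\tag8$$
where
$$e_k=|Y'_k|\,1_{\{u_k\text{ rejected}\}}+2\Lambda b\,1_{\{\text{block }k\text{ short}\}} .$$

*Partial blocks.* Let $I_\tau(p)$ count the slots with state $\tau$ among the first $p$ slots of block $k$. The sum of $g$ over those $p$ slots is
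$$\sum_\tau\psi_\tau b\,(B_\tau\bar u_{k,\tau})_i\,\min\{I_\tau(p)/\nu_\tau,1\}.$$
This differs from $b\,(B\bar u_k)_i\min\{2p/b,1\}$ by at most $2\Lambda\sum_\tau\big(|I_\tau(p)-\psi_\tau p|+2\big)$.

So over any interval inside block $k$, the sum of $M_i\omega-g$ is at most $F_k=2|Y'_k|+2F'_k$, where
$$F'_k=\max_p\Big|\sum_{\text{first }p\text{ slots}}M_i\omega(v)\Big|+2\Lambda\sum_\tau\Big(\max_p|I_\tau(p)-\psi_\tau p|+2\Big).$$
Doob's inequality gives $\mathbb E(F'_k)^4\le C\Lambda^8b^2$.

*Assembling the pieces.* Let slot $t-1$ lie in block $k$, and put $A_k=|X_k|+F_k$. Suppose that $j$ complete blocks lie strictly between the blocks of $t_0$ and $t-1$. Then $\eta(t-t_0)/2\ge4\kappa j$.

By (7), the rounding error is at most $32\Lambda^3+\kappa j$. We use this to spend one of the four drift terms $\kappa j$, and we assign the other three to $S_2$, $S_3$ and $S_4$ below. Together with (8), this yields
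$$q_i(t)\le32\Lambda^3+|X_{k-1}|+F_k+S_1+S_2+S_3+S_4,\tag9$$
where
$$S_1=\sup_{j\ge0}\sum_{r=1}^j\Big(Y(t-r)+\frac\eta2\Big),\qquad S_2=\sup_{j\ge0}\sum_{r=1}^j(Z_{k-r}-\kappa),$$
$$S_3=\sup_{j\ge0}\sum_{r=1}^j(e_{k-r}-\kappa),\qquad S_4=\sup_{j\ge0}\,(A_{k-1-j}-\kappa j).$$
The suprema range over the indices that exist.

**Step 2. Bound each term.**

By Lemma 2(a),
$$\mathbb ES_1\le\frac{4\theta^2\Lambda^2}\eta=\frac{4\Lambda^{-4}}\epsilon,\qquad\mathbb ES_2\le\frac{4\|K_i(\ell)\|^2}\eta .$$

We turn to $S_3$. By the constraints of (1), $G_ju_k$ has standard deviation at most $\delta\sigma_j/\sqrt b\le\sigma_j/\gamma$. Lemma 1(b) gives
$$\mathbb P(u_k\text{ rejected})\le2m\,e^{-\gamma^2/64}\le2\Lambda^{-224}.$$
By a Chernoff bound, a block is short with probability at most $\Lambda e^{-b/(8\Lambda)}$. The Cauchy–Schwarz inequality, Lemma 1(a), (6) and (7) now give
$$\mathbb Ee_k^2\le CV_i^2\Lambda^{-112}+8\Lambda^3b^2e^{-b/(8\Lambda)}\le\Lambda^{-96}/\epsilon^2 .$$
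In particular $\mathbb Ee_k\le\kappa/2$.

The variable $e_k$ depends only on blocks $k-N,\dots,k$. Split the sum in $S_3$ into $N+1$ residue classes, each of which is i.i.d., and apply Lemma 2(a) to each class:
$$\mathbb ES_3\le(N+1)\,\mathbb Ee_k^2/\kappa\le2\Lambda^{-12}/\epsilon .$$

For $S_4$, let $z_0=\Lambda^{-4}/\epsilon$ and $z=5\gamma V_i+z_0$. Then
$$(A_k-z)_+\le(|X_k|-\gamma V_i)_++2\,(|Y'_k|-2\gamma V_i)_++(2F'_k-z_0)_+ .$$
By Lemma 1(a) and (b), the first two terms have second moments at most $CV_i^2e^{-\gamma^2/8}\le\Lambda^{-100}/\epsilon^2$. The third has second moment at most
$$\mathbb E(2F'_k)^4/z_0^2\le C\Lambda^{16}b^2\epsilon^2\le C\Lambda^{-38}/\epsilon^2 .$$
Lemma 2(b) and (7) give
$$\mathbb ES_4\le5\gamma V_i+C\Lambda^{-4}/\epsilon .$$
The same bound holds for $\mathbb E(|X_{k-1}|+F_k)=\mathbb EA_k$.

Substituting into (9),
$$\mathbb Eq_i(t)\le10\gamma V_i+\frac{4\|K_i(\ell)\|^2}\eta+\frac{C\Lambda^{-4}}\epsilon .$$
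Multiply by $c_i$, sum over $i$, and use (6):
$$\mathbb E\langle c,q(t)\rangle\le40\gamma^2\mathcal V+\frac{4\Lambda^{-6}}\epsilon+\frac{C\Lambda^{-2}}\epsilon .$$
This proves (b). The last assertion of the theorem follows from (a) and (b) when $\Lambda_0$ is large. $\square$

## 5. Future work

Proposition 1(b) shows that the value of (1) can be off by one logarithm. We do not know whether some efficient policy achieves a constant factor in every network.

The guarantee depends on the logarithm of the number of inequalities that describe the schedules. It is therefore weak for networks with no compact description, such as general interference graphs.

Our model also assumes that the randomness of service is seen before a schedule is chosen. Multiclass networks with unobserved service times and random routing have noise that depends on the control, and they need a further argument.

Finally, the policy uses the means and covariances of the environment. It would be useful to learn them online and to obtain comparable guarantees at moderate loads.

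## 6. Conclusion

We showed that linear responses with safety margins are optimal up to logarithmic factors in every generalized switch in heavy traffic, with any number of bottlenecks. The optimal cost can be read, to the same accuracy, from a convex program of polynomial size. The key step is that nonnegativity limits the linear part of the queue lengths and unused capacities under every policy.

## Appendix A. Proofs of the lemmas

*Proof of Lemma 1.* The variable $Y$ is a sum of independent centered terms $Y_t$, with $\sum_t\mathbb EY_t^2=1$ and $|Y_t|\le\Lambda/\sqrt b$. Hence $\mathbb EY^4\le3+\Lambda^2/b\le4$, which is (a). Part (b) follows from $e^y\le1+y+y^2$ for $|y|\le1$ and Markov's inequality.

For (c), let $s=\sqrt{\log D}$. Since $y_+\le e^{sy}/s$, part (b) gives $\mathbb E(Y-2s)_+\le1/(Ds)$. Therefore
$$\mathbb E[fY]\le2s\,\mathbb Ef+D\mu\,\mathbb E(Y-2s)_+\le2s\mu+\mu/s\le3s\mu .$$
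Maximize over the unit vector $e$. $\square$

*Proof of Lemma 2.* Part (a) is Kingman's inequality. For (b), the supremum is at most $z+\sum_{j\ge0}(A_j-z-\kappa j)_+$, and $\sum_{j\ge1}(y-\kappa j)_+\le y_+^2/(2\kappa)$. $\square$

*Proof of Lemma 3.* By Carathéodory's theorem, $y$ is dominated by a convex combination of at most $n+1$ schedules, with weights $w_r$. At step $t$, choose a schedule that maximizes $w_rt$ minus the number of times it has been used.

This maximum is positive. So after each step every deficit exceeds $-1$, and the deficits sum to zero. Their absolute values therefore sum to at most $2(n+1)$. Over any run of consecutive steps, the error in each coordinate is at most $4(n+1)\Lambda\le8\Lambda^2$. $\square$

## Appendix B. Proof of Proposition 1

**(a)** There is one channel state. The schedules are $\mathbf 1$ and the vectors $(n-1)e^{(j)}$, where $e^{(j)}$ is the $j$th unit vector. Arrivals are independent, with values in $\{0,2\}$ and mean $1-\epsilon$.

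We use the following result of Hurtado-Lange and Maguluri (2022), stated for one channel state. Let $\lambda=(1-\epsilon)\nu$ with $\nu$ on the boundary of the capacity region, and let $\Sigma$ be the limiting covariance matrix of the arrivals. Then under MaxWeight, in steady state,
$$\epsilon\,\mathbb E\langle\nu,q\rangle\to\tfrac12\operatorname{tr}(H\Sigma),$$
where $H$ is the orthogonal projection onto the span of the normals of the facets containing $\nu$.

Here $\nu=\mathbf 1$ and $\Sigma=I$. The normals $\mathbf 1-e^{(j)}$ span $\mathbb R^n$, so the cost of MaxWeight is $(1+o(1))\,n/(2\epsilon)$.

To bound $\mathcal V$, describe the service vector as $x_0\mathbf 1+(n-1)x-w$. The constraints are $x_0\ge0$, $x\ge0$, $w\ge0$, $x_0+\sum_jx_j\le1$, and nonnegative service. We can take $\Lambda\le Cn$. Choose $\bar x_j=\bar w_j=\epsilon/2$ and $\bar x_0=1-n\epsilon/2$.

We have $M=vI$ with $v\le1$. Let $\Pi=\mathbf 1\mathbf 1^\top/n$ and
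$$N_1=\Big\lceil\frac4{(n-1)^2\delta^2\epsilon^2}\Big\rceil,\qquad N_2=\Big\lceil\frac4{n\,\delta^2\epsilon^2}\Big\rceil .$$
Define the responses as follows:

- The response of $x$ is $v(I-\Pi)/((n-1)N_1)$ for $l\le N_1$.
- The response of $w$ is $-v\Pi/N_2$ for $l\le N_2$.
- All other responses are zero.

Each coordinate of $x$ and $w$ has a response of norm at most $\delta\epsilon/2$. The sum $x_0+\sum_jx_j$ does not respond, and the remaining constraints have slack at least $1/2$. So the point is feasible.

It has $K(l)=v(1-l/N_1)_+(I-\Pi)+v(1-l/N_2)_+\Pi$. Therefore
$$\mathcal V\le\delta n\big(\sqrt{N_1}+\sqrt{N_2/n}\big)\le C/\epsilon ,$$
and Theorem 1(b) applies.

**(b)** Take unit costs and the schedules $(2,1)$ and $(0,3)$, so that $P=\{s\ge0:s_1\le2,\ s_1+s_2\le3\}$. Let $\alpha=\sqrt\Lambda$, let $\zeta(t)$ be fair signs, and put
$$a_1=2-\alpha\epsilon+\zeta,\qquad a_2=3-2\epsilon-a_1 .$$
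Then $M=(1,-1)^\top$. The sequence $K(l)=(1-l/N_1)_+M$ with $N_1=\lceil(\delta\alpha\epsilon)^{-2}\rceil$ is feasible. Hence $\mathcal V\le C/(\alpha\epsilon)$.

Under any policy, $q_1$ at the end of a time window is at least the sum of $\zeta-\alpha\epsilon$ over that window. The total $q_1+q_2$ decreases by at most $2\epsilon$ per slot.

Let $y=(\log\alpha)/4$. Consider the last $\lfloor\alpha/y\rfloor$ disjoint windows of length $\lfloor y/(\alpha\epsilon)^2\rfloor$ before a given time. Over their total duration, $q_1+q_2$ decreases by at most $2/(\alpha\epsilon)$.

By the central limit theorem, for large $\alpha$ and small $\epsilon$ each window has $\sum\zeta\ge2y/(\alpha\epsilon)$ with probability at least $e^{-3y}=\alpha^{-3/4}$. So with probability at least $1/2$, some window does. On that event $q_1+q_2\ge(y-2)/(\alpha\epsilon)$ at the given time. Therefore $\mathrm{OPT}\ge\log\Lambda/(C\alpha\epsilon)$. $\square$
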